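\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\loc}{{\rm loc}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\dm}[1]{[\![#1]\!]}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}:}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
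\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Regularity of stationary solutions]{Regularity of stationary multivalued maps and of critical points with a topological constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Sobolev map which is stationary for the Dirichlet energy under domain variations is H\"older continuous, in every dimension, as soon as its components in some basis have Laplacians bounded from below. Such maps also have higher integrable gradients and form a strongly compact class. There are two applications. First, Almgren's $Q$-valued maps that are stationary for inner and outer variations are H\"older continuous in any dimension and codimension, and are analytic outside a closed set of codimension at least one. This was known for two-dimensional domains. Second, the regularity theory of Novack, Restrepo and Skorobogatova for semilinear problems with a spanning condition holds for all critical points: their lower frequency bound is automatic.
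\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper is about the regularity of critical points, as opposed to minimizers, of Dirichlet-type energies whose admissible functions can vanish on hypersurfaces or cross each other. Our starting point is the work of Novack, Restrepo and Skorobogatova \cite{NRS}. They minimize $\int_\Om|\nabla u|^2+F(u)$, possibly with a volume constraint, among functions $u:\Om\to[0,1]$ whose level set $\{u=1\}$ spans a wire frame in the homotopic sense of \cite{HP}. Examples are surfaces of least capacity and the diffuse Plateau problem of \cite{MNR}. In terms of $v=1-u\in W^{1,2}_\loc(\Om;[0,1])$, with $\Om\subset\R^d$ open, the criticality conditions are
\begin{align}
&\int_\Om\big(|\nabla v|^2+G(v)\big)\Div g-2\,\nabla v\cdot\nabla g\,\nabla v=0&&\mbox{for all }g\in C_c^\infty(\Om;\R^d),\label{eq:v inner}\\
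&\int_\Om2\,\nabla v\cdot\nabla(v\varphi)+G'(v)\,v\,\varphi=0&&\mbox{for all }\varphi\in C_c^\infty(\Om),\label{eq:v outer}\\
&\int_\Om2\,\nabla v\cdot\nabla\varphi+G'(v)\,\varphi\le0&&\mbox{for all }\varphi\in C_c^\infty(\Om;[0,\infty)),\label{eq:v ineq}
\end{align}
where
\begin{equation}\label{eq:G}
G\in C^2([0,1]),\qquad G(0)=G'(0)=G'(1)=0 .
\end{equation}
The regularity theory of \cite{NRS} needs one more hypothesis: Almgren's frequency of $v$ must be locally bounded away from zero along the free boundary. It is verified there for minimizers, by a comparison argument with cup competitors. For other critical points even continuity is left open. In the closely related theory of segregated configurations \cite{TT}, Lipschitz continuity is part of the definition; see also the survey \cite{OV}.

When $G=0$, conditions \eqref{eq:v inner}--\eqref{eq:v outer} are the inner and outer variation equations of the two-valued function $\pm v$. The gap just described is thus the simplest case of a basic question in Almgren's theory \cite{Alm,DLS}. A map $u=\sum_{i=1}^Q\dm{u_i}\in W^{1,2}_\loc(\Om;\Acal_Q(\R^m))$ is called {\bf stationary} if
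\begin{align}
&\int_\Om\sum_i\Big(|Du_i|^2\,\Div g-2\,Du_i:(Du_i\,\nabla g)\Big)=0,\label{eq:Q inner}\\
&\int_\Om\sum_iDu_i:\Big(D_x\psi(x,u_i)+D_y\psi(x,u_i)\,Du_i\Big)=0\label{eq:Q outer}
\end{align}
for all $g\in C_c^\infty(\Om;\R^d)$ and all smooth $\psi:\Om\times\R^m\to\R^m$ that are compactly supported in $x$ and satisfy $|D_y\psi|\le C$ and $|\psi|+|D_x\psi|\le C(1+|y|)$. These maps are the model for the linearization of stationary integral varifolds near planes of higher multiplicity. Almgren proved that minimizers are H\"older continuous. For stationary maps on two-dimensional domains, continuity was studied by C.-C.~Lin \cite{LinCC}. Hirsch and Spolaor \cite{HS} proved that these maps are H\"older continuous, with a singular set of dimension at most one. In higher dimensions they obtained a compactness theorem under the assumption of equicontinuity, and they treated two-valued Lipschitz stationary graphs in \cite{HS2}. To our knowledge, the continuity of stationary maps was not known for any $d\ge3$ and $Q\ge2$.

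\subsection{Main results}
We answer both questions through one theorem on single-valued maps. The stress tensor of $U\in W^{1,2}_\loc(\Om;\R^M)$ is
\[
T_U=\tfrac12|\nabla U|^2\,\Id-\nabla U^{\top}\nabla U .
\]
Fix a basis $\xi_1,\dots,\xi_M$ of $\R^M$, not necessarily orthogonal. For $\Lambda\ge0$, let $\Scal(\Om,\Lambda)$ be the set of all $U\in W^{1,2}_\loc(\Om;\R^M)$ such that, in the sense of distributions,
\begin{align}
\tag{H1}\label{H1}&\Delta(\xi_i\cdot U)\ge-\Lambda\qquad\mbox{for }i=1,\dots,M,\\
\tag{H2}\label{H2}&|\Div T_U|\le\Lambda\,|\nabla U| .
\end{align}
No equation is imposed on the support of $\Delta U$.

\begin{theorem}[Stationary maps with subharmonic components]\label{thm:general}
There are $\alpha\in(0,1)$, $p>2$ and $C$, depending only on $d$ and on the basis $\{\xi_i\}$, with the following properties.

\smallskip\noindent{\bf (i):} Every $U\in\Scal(B_1,\Lambda)$ satisfies
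\[
[U]_{C^\alpha(B_{1/2})}+\|\nabla U\|_{L^p(B_{1/2})}\le C\big(\|\nabla U\|_{L^2(B_1)}+\Lambda\big).
\]

\noindent{\bf (ii):} Every sequence in $\Scal(\Om,\Lambda)$ that is bounded in $W^{1,2}_\loc(\Om)$ has a subsequence converging strongly in $W^{1,2}_\loc(\Om)$ to an element of $\Scal(\Om,\Lambda)$.
\end{theorem}

\begin{theorem}[Regularity of stationary $Q$-valued maps]\label{thm:Q}
Let $d$, $m$, $Q$ be arbitrary, and let $u\in W^{1,2}_\loc(\Om;\Acal_Q(\R^m))$ be stationary.

\smallskip\noindent{\bf (i):} There are $\alpha\in(0,1)$, $p>2$ and $C$, depending only on $d$, $m$ and $Q$, such that
\[
r^\alpha[u]_{C^\alpha(B_{r/2}(x))}+r\Big(\fint_{B_{r/2}(x)}|Du|^p\Big)^{1/p}\le C\,r\Big(\fint_{B_r(x)}|Du|^2\Big)^{1/2}\qquad\mbox{whenever }B_r(x)\subset\Om .
\]

\noindent{\bf (ii):} If stationary maps $u_k$ have locally bounded energies and converge to a map $u_\infty$ in $L^2_\loc$, then $|Du_k|^2\to|Du_\infty|^2$ in $L^1_\loc$.

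\smallskip\noindent{\bf (iii):} There is a relatively closed set $\Sigma\subset\Om$ of Hausdorff dimension at most $d-1$ such that, near each point of $\Om\setminus\Sigma$, $u=\sum_jq_j\dm{h_j}$ with positive integers $q_j$ and harmonic maps $h_j$ whose graphs are disjoint.
\end{theorem}

\begin{theorem}[Regularity of all critical points with a spanning condition]\label{thm:fb}
Let $d\ge2$, let $G$ satisfy \eqref{eq:G}, and let $v\in W^{1,2}_\loc(\Om;[0,1])$ satisfy \eqref{eq:v inner}--\eqref{eq:v ineq}.

\smallskip\noindent{\bf (i):} The function $v$ is locally Lipschitz.

\smallskip\noindent{\bf (ii):} In each connected component of $\Om$ where $v\not\equiv0$, the set $\{v=0\}$ is the union of an analytic hypersurface and a relatively closed set of Hausdorff dimension at most $d-2$. If $d=2$, it is a locally finite union of arcs meeting at equal angles.
\end{theorem}

\begin{remark}[Optimality of the assumptions]
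The map $x/|x|$ on $\R^3$ has divergence-free stress, and its Laplacian is a locally finite measure. So \eqref{H1} cannot be replaced by the requirement that $\Delta U$ be a measure. Adding a zero component to this map shows that one subharmonic component is not enough either. Condition \eqref{H2} cannot be dropped, since subharmonic functions in $W^{1,2}$ may be unbounded.
\end{remark}

\begin{remark}[Optimality of the conclusions]
The $Q$-valued map $z^{1/Q}$ is stationary, so Lipschitz continuity fails in Theorem \ref{thm:Q}, and hence in Theorem \ref{thm:general}. The four-valued function
\[
\dm{1+x_1^+}+\dm{1-x_1^+}+\dm{-1+x_1^-}+\dm{-1-x_1^-}
\]
is stationary, and it is not a sum of harmonic functions near any point of $\{x_1=0\}$. So the dimension $d-1$ in Theorem \ref{thm:Q}.(iii) is sharp. The exponents $\alpha$ and $p$ come from a compactness argument, and we do not determine their best values.
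\end{remark}

\subsection{Discussion}

\subsubsection{Commentary on proofs and structure of the article}
Stationarity makes $r^{2-d}\int_{B_r}|\nabla U|^2$ monotone. As for stationary harmonic maps \cite{LinFH}, the obstruction to regularity is therefore concentration of energy in codimension two. The picture to keep in mind is $v=(1+\delta\log|(x_1,x_2)|)^+$ with $\delta$ small. Its energy, of order $\delta$, is spread over about $1/\delta$ dyadic scales, each of which carries an amount of order $\delta^2$. In the plane, the holomorphic Hopf differential excludes this behavior. In higher dimensions the concentration set may bend and split, and at leading order it can behave like a stationary varifold of codimension two. A contradiction has to be extracted from the terms of order $\delta^2$, with errors that are smaller still.

In Section \ref{s:prelim} we write the first variation of the energy as a double integral against $\Delta U$, as one does for vorticities of one sign in fluid mechanics \cite{Del,Sch}. We split the Newtonian kernel into a screened part of range $s$ and a remainder, and we vary along the gradient of a function $\varphi$. The remainder contributes with a good sign if $\varphi$ is convex and $\Delta U$ points in a nearly constant direction. The screened part is the integral of a local stress tensor. It has a good sign wherever
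\begin{equation}\label{eq:two convex}
\Delta\varphi\ge2\,\lambda_{\max}(D^2\varphi),
\end{equation}
and it contains a positive term which measures the energy at scale $s$.

Section \ref{s:convex} constructs the test function. Given a set of small $(d-1)$-dimensional content, we find a function with small gradient that satisfies $0\le D^2\varphi\le\Id$ everywhere and $\Delta\varphi\ge2$ on the set, up to small errors. It then satisfies \eqref{eq:two convex} on the set. No flatness or rectifiability is required. The construction solves a degenerate Monge--Amp\`ere problem twice, first in $\R^d$ and then on hyperplanes. It relies on the Alexandrov--Bakelman--Pucci argument, and it is close in spirit to the study of null sets in \cite{ACP}. Divergence-free tensors are tested with convex functions by Serre \cite{Ser}, and their concentrations are studied in \cite{DPR,GR}. These works influenced our approach, although we use none of their results.

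In Section \ref{s:compactness} we obtain a bound for the energy at one scale in terms of the oscillation of the direction of $\Delta U$. By \eqref{H1}, the dyadic averages of this direction form a bounded martingale which stays away from the origin. The oscillations can therefore be summed over scales. This gives strong compactness, and then Theorem \ref{thm:general}.

Section \ref{s:applications} contains the applications. For $Q$-valued maps we use Almgren's device of projecting the values onto a coordinate axis and ordering them. The outer variations show that the sum of the $k$ largest values is subharmonic, which is \eqref{H1} for a non-orthogonal basis.

\subsubsection{Further remarks}

\begin{remark}[Relation to the proof for minimizers]
The H\"older estimate behind Theorem \ref{thm:fb} uses only \eqref{eq:v inner}, \eqref{eq:v ineq} and a bound on $G'$. It does not involve the spanning condition, competitors, or the frequency function. In particular it gives a different proof of the lower frequency bound of \cite[Section 4.2]{NRS}. Once that bound is known, the passage to Lipschitz continuity and to the structure of the free boundary is due to \cite{NRS}, building on \cite{TT}.
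\end{remark}

\begin{remark}[Stationary vorticities]
For $M=1$ and $\Lambda=0$, Theorem \ref{thm:general} concerns subharmonic functions with divergence-free stress. In the plane, this stationarity condition describes limiting vorticities in Ginzburg--Landau theory \cite{SS}. Since $M=1$ makes the direction of $\Delta U$ constant, the martingale term in Lemma \ref{lemma:local} vanishes in this case.
\end{remark}

\subsection{Notation}
We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $|E|$ for Lebesgue measure. In Sections \ref{s:prelim}--\ref{s:compactness}, the constants $C$ depend only on $d$ and on the basis $\{\xi_i\}$. In these sections we assume $d\ge3$. Theorem \ref{thm:general} for $d\le2$ follows by adding variables on which $U$ does not depend.

\section{Monotonicity properties and a virial identity}\label{s:prelim}

\subsection{Monotonicity and growth estimates}
Let $U\in\Scal(\Om,\Lambda)$, and let $\{\xi_i^*\}$ be the basis dual to $\{\xi_i\}$. By \eqref{H1}, $\nu_i=\Delta(\xi_i\cdot U)+\Lambda$ is a non-negative Radon measure. We set
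\[
\nu=\sum_i\nu_i,\qquad\sigma=\sum_i\nu_i\,\xi_i^*,\qquad\xi=\sum_i\xi_i .
\]
Then $\Delta U=\sigma+f$ for a constant vector $f$ with $|f|\le C\Lambda$, and $\xi\cdot\sigma=\nu$. In particular, for every bounded Borel set $A$ with closure in $\Om$,
\begin{equation}\label{eq:cone}
C^{-1}\nu(A)\le|\sigma(A)|\le C\,\nu(A).
\end{equation}
The class is invariant under adding constants, and $\lambda^{-1}U(x_0+r\,\cdot)$ satisfies \eqref{H1}--\eqref{H2} with $\Lambda r^2/\lambda$ in place of $\Lambda$. For $B_r(x)\subset\Om$ and for a non-negative measure $\mu$, define
\[
\Theta(x,r)=\Big(r^{2-d}\int_{B_r(x)}|\nabla U|^2\Big)^{1/2}+|B_1|^{1/2}\Lambda r^2,\qquad I(\mu)=\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|^{d-2}} .
\]

\begin{lemma}[Monotonicity and growth]\label{lemma:mon}
The function $\Theta(x,\cdot)$ is non-decreasing. If it is constant and $\Lambda=0$, then $U$ is homogeneous of degree zero about $x$. Moreover, if $B_{2r}(x)\subset\Om$, then
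\begin{equation}\label{eq:growth}
\nu(B_r(x))\le C\,r^{d-2}\,\Theta(x,2r),\qquad I\big(\nu\mres B_r(x)\big)\le C\,r^{d-2}\,\Theta(x,2r)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Take $x=0$ and set $D(r)=r^{2-d}\int_{B_r}|\nabla U|^2$. Testing $\Div T_U$ with radial vector fields gives, for a.e.~$r$,
\begin{equation}\label{eq:D'}
D'(r)=2r^{2-d}\int_{\pa B_r}|\pa_rU|^2+2r^{1-d}\int_{B_r}y\cdot\Div T_U\,dy .
\end{equation}
By \eqref{H2} and the Cauchy--Schwarz inequality, the last term is at least $-2|B_1|^{1/2}\Lambda r\sqrt{D(r)}$. The first two claims follow.

For \eqref{eq:growth} we may take $r=1$. Let $\zeta\in C_c^\infty(B_2;[0,1])$ equal $1$ on $B_1$. For $w\in C_c^\infty(\R^d)$, the Sobolev inequality gives
\[
\Big|\int\zeta w\,d\nu\Big|=\Big|\int-\nabla(\xi\cdot U)\cdot\nabla(\zeta w)+M\Lambda\,\zeta w\Big|\le C\,\Theta(0,2)\,\|\nabla w\|_{L^2}.
\]
A choice of $w$ equal to $1$ on $B_2$ gives the first bound. The second one holds because $I(\zeta\nu)$ is a constant multiple of the squared norm of $\zeta\nu$ in $\dot H^{-1}(\R^d)$.
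\end{proof}

\subsection{Screened potentials}
For $s\in(0,\infty]$, let
\[
\Gamma_s(x)=\int_0^\infty e^{-t/s^2}\,\frac{e^{-|x|^2/4t}}{(4\pi t)^{d/2}}\,dt,\qquad k_s(r)=\int_0^\infty e^{-t/s^2}\,\frac{e^{-r^2/4t}}{(4\pi t)^{d/2}}\,\frac{dt}{2t}.
\]
Thus $\Gamma_s$ is the fundamental solution of $-\Delta+s^{-2}$, the kernel $\Gamma_\infty$ is the Newtonian one, and $\nabla\Gamma_s(x)=-k_s(|x|)\,x$. Put $r=|x|$ and $s<\infty$. From $t/s^2+r^2/8t\ge r/2s$ and from scaling we get
\begin{equation}\label{eq:Gamma bounds}
\Gamma_s\le Cr^{2-d}e^{-r/2s},\qquad|\nabla\Gamma_s|+s^{-1}\Gamma_s\le Cr^{1-d}e^{-r/4s},\qquad\Gamma_s\ge C^{-1}s^{2-d}\ \mbox{ on }B_s .
\end{equation}
From $0\le1-e^{-t/s^2}\le\min\{1,t/s^2\}$ we see that $k=k_\infty-k_s$ satisfies
\begin{equation}\label{eq:k bounds}
0\le k(r)\le C\min\{r^{-d},s^{-2}r^{2-d}\},\qquad|k'(r)|\le Cr^{-d-1}.
\end{equation}

\begin{lemma}[Virial identity]\label{lemma:virial}
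Let $\sigma$ be an $\R^M$-valued measure with compact support and $I(|\sigma|)<\infty$. Set
\[
V_s=\Gamma_s*\sigma,\qquad e_s=|\nabla V_s|^2+s^{-2}|V_s|^2,\qquad T_s=\tfrac12e_s\,\Id-\nabla V_s^\top\nabla V_s .
\]
Then $\int e_s=\iint\Gamma_s(x-y)\,d\sigma(x)\cdot d\sigma(y)$, and every compactly supported Lipschitz vector field $g$ satisfies
\begin{equation}\label{eq:virial}
\int T_s:\nabla g=\frac12\iint\big(g(x)-g(y)\big)\cdot(x-y)\,k_s(|x-y|)\,d\sigma(x)\cdot d\sigma(y).
\end{equation}
\end{lemma}

\begin{proof}
The first formula is classical. If $\sigma$ is smooth, then $\Div T_s=\nabla V_s^\top\sigma$. Hence
\[
\int T_s:\nabla g=-\iint g(x)\cdot\nabla\Gamma_s(x-y)\,\sigma(x)\cdot\sigma(y)\,dx\,dy,
\]
and symmetrizing in $x$ and $y$ gives \eqref{eq:virial}. In general we mollify $\sigma$ with a radial kernel. The left side converges because $e_s$ is integrable. The kernel on the right is continuous off the diagonal and bounded by a multiple of $|x-y|^{2-d}$. Its mollifications obey the same bound, since $|x|^{2-d}$ is superharmonic. Dominated convergence applies.
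\end{proof}

\section{Convex functions adapted to a measure}\label{s:convex}

Let $\Kcal(\R^k)$ be the set of functions $\chi:\R^k\to\R$ such that both $\chi$ and $|y|^2/2-\chi$ are convex. Equivalently, $\chi\in C^{1,1}$ and $0\le D^2\chi\le\Id$ a.e. We use two classical facts on the Monge--Amp\`ere measure, which for such functions is $\det D^2\chi\,dy$; see \cite[Chapter 1]{Gut}.
\begin{itemize}
\item[(a)] It is weakly continuous under locally uniform convergence.
\item[(b)] If it vanishes in a ball, then $\chi$ coincides in that ball with the convex envelope of its boundary values.
\end{itemize}

\subsection{One degenerate direction}

\begin{lemma}[Flattening on a set of small measure]\label{lemma:one}
Let $k\ge1$, $\chi_0\in\Kcal(\R^k)$ and $\eta\in(0,1)$, and let $O\subset\R^k$ be open and bounded. There is $\chi\in\Kcal(\R^k)$ such that
\[
\det D^2\chi=0\quad\mbox{a.e.~in }O,\qquad0\le\chi-(1-\eta)\chi_0\le C(k)\,\frac{|O|^{2/k}}{\eta}\quad\mbox{on }\R^k .
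\]
\end{lemma}

\begin{proof}
By exhaustion, compactness and (a), we may assume that $O$ is a finite union of balls, so that $|\overline O|=|O|$. Set $\chi_1=(1-\eta)\chi_0$, and consider the functions $\chi\in\Kcal(\R^k)$ with $\chi\ge\chi_1$ and $\det D^2\chi=0$ a.e.~in $O$. If $O\subset B_R$, then $\frac12\dist(\cdot,B_R)^2$ plus a large constant is one of them. By (a), one of them minimizes $\int(\chi-\chi_1)e^{-|y|^2}dy$, and we call it $\chi$. Put
\[
\psi=|y|^2/2-\chi,\qquad\psi_1=|y|^2/2-\chi_1 .
\]
Both functions are convex, $\psi\le\psi_1$, and $D^2\psi_1\ge\eta\,\Id$. Let $\psi^*$ and $\psi_1^*$ be their Legendre transforms.

\step{Step 1 (location of the contact points)} We claim that
\begin{equation}\label{eq:contact}
\{p:\psi^*(p)>\psi_1^*(p)\}\subset\nabla\psi(\overline O).
\end{equation}
Suppose that $p$ belongs to the left side but not to the right side. Then the maximum of $p\cdot y-\psi(y)$ over $\overline O$ is less than $\psi^*(p)\in(-\infty,\infty]$. Hence there is an affine function $L$ with gradient $p$ such that $L\le\psi_1$ everywhere, $L<\psi$ on $\overline O$, and $L>\psi$ somewhere. Let $\chi'$ be the convex envelope of
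\[
w=\min\{\chi,\ |y|^2/2-L\}.
\]
Then $\chi_1\le\chi'\le\chi$ and $\chi'\ne\chi$. We contradict minimality by showing that $\chi'$ is a competitor.

Since $|y|^2/2-w=\max\{\psi,L\}$ is convex, $w(y+h)+w(y-h)-|h|^2\le2w(y)$ for all $y$ and $h$. So for fixed $h$ the convex function $\frac12\big(\chi'(y+h)+\chi'(y-h)-|h|^2\big)$ lies below $w$, and therefore below $\chi'$. This proves $\chi'\in\Kcal(\R^k)$.

In $O$ we have $w=\chi$. The Hessians of $\chi'$ and $\chi$ agree a.e.~on $O\cap\{\chi'=w\}$, so $\det D^2\chi'=0$ a.e.~there. At a point of $\{\chi'<w\}$, the function $\chi'$ cannot have a second order expansion with positive definite Hessian. If it did, the maximum of $\chi'$ and a slightly raised tangent plane would be a larger convex minorant of $w$. Thus $\det D^2\chi'=0$ a.e.~in $O$, and \eqref{eq:contact} follows.

\step{Step 2 (the uniform bound)} Fix $y_0$, and let $h_0=\psi_1(y_0)-\psi(y_0)=\chi(y_0)-\chi_1(y_0)$. By the uniform convexity of $\psi_1$,
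\[
\psi^*(p)-\psi_1^*(p)\ge h_0-\frac{|p-\nabla\psi_1(y_0)|^2}{2\eta}.
\]
So the left side of \eqref{eq:contact} contains a ball of radius $\sqrt{2\eta h_0}$. The right side has measure at most $|O|$, because $\nabla\psi$ is $1$-Lipschitz. Hence $h_0\le C(k)|O|^{2/k}/\eta$.
\end{proof}

\subsection{Two degenerate directions}
For a non-negative measure $\nu$ on $\R^d$, let
\[
\Mcal\nu(x)=\sup_{r>0}\frac{\nu(B_r(x))}{r^{d-1}} .
\]
This function is lower semicontinuous.

\begin{proposition}[The test function]\label{prop:test}
There is $\kappa_0(d)>0$ with the following property. Let $0<\kappa\le\kappa_0$, let $\nu$ be a non-negative measure of mass at most $1$ supported in $[0,1]^d$, and set $E=\{\Mcal\nu>\kappa^{-8d}\}$. Then there is $\varphi\in C^{1,1}(\R^d)$ such that
\begin{align}
-C\kappa\,\Id\le D^2\varphi\le(1+C\kappa)\,\Id\qquad&\mbox{a.e.~in }\R^d,\label{eq:phi 1}\\
\Delta\varphi\ge2-C\kappa\qquad&\mbox{a.e.~in }E,\label{eq:phi 2}\\
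|\varphi|+|\nabla\varphi|\le C\kappa\qquad&\mbox{on }[0,1]^d .\label{eq:phi 3}
\end{align}
\end{proposition}

\begin{proof}
Set $\eta=\kappa^2$, so that $E=\{\Mcal\nu>\eta^{-4d}\}$. Let $O=\{\Mcal\nu>\eta^{-2d}\}$, a bounded open set containing $E$. We will repeatedly use the following interpolation inequality: if $|w|\le C\theta^2r^2$ and $|D^2w|\le C$ on a ball of radius $r$, with $\theta\le1$, then $|\nabla w|\le C\theta r$ on the concentric ball of radius $r/2$.

\step{Step 1 (first direction)} By Vitali's lemma, $O$ is covered by balls $B_{5r_i}(x_i)$ with $\sum r_i^{d-1}\le\eta^{2d}$. Hence $|O|\le C\eta^{2d}$. Lemma \ref{lemma:one}, applied to $\chi_0=|y|^2/2$, gives $\chi\in\Kcal(\R^d)$ with $\det D^2\chi=0$ a.e.~in $O$ and $|\chi-(1-\eta)|y|^2/2|\le C\eta^3$. By interpolation,
\begin{equation}\label{eq:chi close}
\big|\chi-|y|^2/2\big|+|\nabla\chi-y|\le C\eta\qquad\mbox{on }[0,1]^d .
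\end{equation}

\step{Step 2 (local reduction to a hyperplane)} Fix $y\in O$, and set $R=\dist(y,\R^d\setminus O)$ and $r=\eta R$. Let $L$ be the tangent plane of $\chi$ at $y$, and let $\bar\chi=\chi-L\ge0$. By (b) and Carath\'eodory's theorem, $y=\sum_{i=0}^d\theta_ix_i$ is a convex combination of points $x_i\in\pa B_R(y)$ with $\sum\theta_i\bar\chi(x_i)=0$. We may assume $\theta_0\ge1/(d+1)$. With $\tau=(x_0-y)/R$, the function $\bar\chi$ then vanishes on the segment
\[
\{y+t\tau:|t|\le R/(d+1)\},
\]
and so does $\nabla\bar\chi$. For $x'\perp\tau$ with $|x'|\le r$, the convex function $t\mapsto\bar\chi(y+x'+t\tau)$ thus takes values in $[0,r^2/2]$ for $|t|\le R/(d+1)$. Its slope for $|t|\le r$ is at most $Cr^2/R$ in absolute value. Therefore
\begin{equation}\label{eq:cylindrical}
|\bar\chi(y+x'+t\tau)-\bar\chi(y+x')|\le C\eta r^2\qquad\mbox{for }|x'|\le r,\ |t|\le r .
\end{equation}

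\step{Step 3 (second direction)} Choose $z\notin O$ with $|z-y|=R$. Each $x\in E\cap B_r(y)$ has a radius $\rho$ with
\[
\eta^{-4d}\rho^{d-1}<\nu(B_\rho(x))\le\nu(B_{\rho+2R}(z))\le\eta^{-2d}(\rho+2R)^{d-1}.
\]
For small $\eta$ this forces $\rho\le R$, so that $B_\rho(x)\subset B_{3R}(z)$. By Vitali's lemma, $E\cap B_r(y)$ is covered by balls of radii $5\rho_i$ with
\[
\sum\rho_i^{d-1}\le\eta^{4d}\,\nu(B_{3R}(z))\le C\eta^{2d}R^{d-1}\le C(\eta r)^{d-1}.
\]
Hence the projection of $(E\cap B_r(y))-y$ onto $\tau^\perp$ lies in a bounded open set $O'\subset\tau^\perp$ of $(d-1)$-dimensional measure at most $C(\eta r)^{d-1}$. Apply Lemma \ref{lemma:one} in $\tau^\perp$ to $O'$ and to $\chi_0(x')=\bar\chi(y+x')$. We get $\chi'\in\Kcal(\tau^\perp)$ whose Hessian is degenerate a.e.~in $O'$ and which satisfies $|\chi'-\chi_0|\le C\eta r^2$ for $|x'|\le r$. Define
\[
\chi_y(y+x'+t\tau)=L(y+x'+t\tau)+\chi'(x').
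\]
Then $\chi_y\in\Kcal(\R^d)$, and $D^2\chi_y$ has rank at most $d-2$ a.e.~in $E\cap B_r(y)$. By \eqref{eq:cylindrical} and interpolation,
\begin{equation}\label{eq:chi y}
\Delta\chi_y\le d-2\ \mbox{ a.e.~in }E\cap B_r(y),\qquad\frac{|\chi_y-\chi|}{r^2}+\frac{|\nabla(\chi_y-\chi)|}{r}\le C\kappa\ \mbox{ on }B_{r/2}(y).
\end{equation}

\step{Step 4 (gluing)} The radius $r(y)=\eta\,\dist(y,\R^d\setminus O)$ is an $\eta$-Lipschitz function of $y$. Whitney's construction gives points $y_j\in O$ and a smooth partition of unity $\{\zeta_j\}$ on $O$ such that $\zeta_j$ is supported in $B_{r_j/2}(y_j)$, where $r_j=r(y_j)$. These balls have overlap at most $C$, and $r_j|\nabla\zeta_j|+r_j^2|D^2\zeta_j|\le C$. Set
\[
\hat\chi=\chi+\sum_j\zeta_j\,(\chi_{y_j}-\chi).
\]
By \eqref{eq:chi y}, the partial sums of the series are bounded in $C^{1,1}(\R^d)$. So $\hat\chi-\chi$ belongs to $C^{1,1}(\R^d)$, vanishes outside $O$, and has $C^1$ norm at most $C\kappa$. Moreover,
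\[
D^2\hat\chi=D^2\chi\quad\mbox{a.e.~outside }O,\qquad\Big|D^2\hat\chi-\sum_j\zeta_jD^2\chi_{y_j}\Big|\le C\kappa\quad\mbox{a.e.~in }O.
\]
The conditions $0\le H\le\Id$ and $\tr H\le d-2$ on a symmetric matrix $H$ are preserved by convex combinations. Together with \eqref{eq:chi close}, this shows that $\varphi=|y|^2/2-\hat\chi$ satisfies \eqref{eq:phi 1}--\eqref{eq:phi 3}.
\end{proof}

\section{Compactness and regularity: Proof of Theorem \ref{thm:general}}\label{s:compactness}

\subsection{The energy at a single scale}
Let $U\in\Scal(\Om,\Lambda)$, with $\nu$ and $\sigma$ as in Section \ref{s:prelim}. Fix a translate of the standard grid of half-open dyadic cubes, and let $\Dcal_j$ be the family of its cubes of side $2^{-j}$. For $P\in\Dcal_j$ with center $x_P$, let $\frac12P$ be the concentric cube of half the side, and set
\[
P^*=B_{8d\,2^{-j}}(x_P),\qquad\Theta(P)=\Theta(x_P,8d\,2^{-j}).
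\]
Suppose that $P^*\subset\Om$. By Lemma \ref{lemma:mon},
\begin{equation}\label{eq:Theta cubes}
\begin{aligned}
&\Theta(P')\le C\,\Theta(P)&&\mbox{for every dyadic cube }P'\subset P,\\
&\nu(P\cap B_\rho(x))\le C\,\Theta(P)\,\rho^{d-2}&&\mbox{for all }x\in P,\ \rho>0 .
\end{aligned}
\end{equation}
For $x\in P\in\Dcal_j$ with $\nu(P)>0$, define
\[
c_j(x)=\frac{\sigma(P)}{\nu(P)} .
\]
The functions $c_j$ form a martingale with respect to $\nu$, and $C^{-1}\le|c_j|\le C$ by \eqref{eq:cone}. The energy of $\nu$ at scale $2^{-i}$ is measured by the density
\[
\mathcal E_i(x)=2^{i(2d-2)}\,\nu\big(B_{2^{-i}}(x)\big)^2 .
\]
Finally, set $\beta_1=8d+1$ and $\beta_2=1+(d-1)(8d+2)$.

\begin{lemma}[Estimate at one scale]\label{lemma:local}
There is $n_0(d)$ such that, if $n\ge n_0$, $P\in\Dcal_j$ and $P^*\subset\Om$, then
\begin{equation}\label{eq:local}
\int_{\frac12P}\mathcal E_{j+\beta_1n}\,dx\le C\,2^{-n}\,\Theta(P)^2\,2^{-j(d-2)}+C\,n\,\Theta(P)\int_P|c_{j+\beta_2n}-c_j|^2\,d\nu .
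\end{equation}
\end{lemma}

\begin{proof}
The inequality is invariant under dilations and under multiplication of $U$ by constants. By Lemma \ref{lemma:mon} we may therefore assume that $j=0$, that $P=[0,1)^d$, and that $\Theta(P)$ equals a fixed constant so small that $\nu(P)\le1$. From now on $\nu$ and $\sigma$ denote the restrictions of these measures to $P$. Then $I(\nu)\le C$, and we use the notation $V_s$, $e_s$, $T_s$ of Lemma \ref{lemma:virial}. Set
\[
\kappa=2^{-n},\qquad s=\kappa^{\beta_1},\qquad\rho=\kappa s,\qquad t=\kappa\rho^{d-1}=\kappa^{\beta_2}.
\]
Let $E$ and $\varphi$ be given by Proposition \ref{prop:test}. Fix a cutoff $\zeta$ with values in $[0,1]$, equal to $1$ on $\frac12P$ and compactly supported in the interior of $P$. Our test field is $g=\nabla(\zeta\varphi)$. By \eqref{eq:phi 1} and \eqref{eq:phi 3},
\begin{equation}\label{eq:g}
|g|\le C\kappa,\qquad|\nabla g-\zeta D^2\varphi|\le C\kappa,\qquad\big(g(x)-g(y)\big)\cdot(x-y)\ge-C\kappa|x-y|^2 .
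\end{equation}

\step{Step 1 (stationarity)} The map $h=U+V_\infty$ satisfies $\Delta h=f$ in the interior of $P$, and $\|\nabla h\|_{L^2(P)}\le C$. So $h$ is smooth there, and $|\nabla h|\le C$ on the support of $\zeta$. Expand the quadratic expression $T_U$ with $U=h-V_\infty$, and integrate by parts in the terms containing $h$. This gives
\[
\int T_U:\nabla g=\int T_\infty:\nabla g+\int f\cdot(\nabla U\,g)+\int(\nabla h\,g)\cdot d\sigma .
\]
By \eqref{H2} and \eqref{eq:g}, we conclude that $|\int T_\infty:\nabla g|\le C\kappa$. We now apply Lemma \ref{lemma:virial} with the parameters $\infty$ and $s$, and subtract. With $k=k_\infty-k_s$, we obtain
\begin{equation}\label{eq:split}
\int T_s:\nabla g+\frac12\iint K(x,y)\,d\sigma(x)\cdot d\sigma(y)\le C\kappa,
\end{equation}
where $K(x,y)=\big(g(x)-g(y)\big)\cdot(x-y)\,k(|x-y|)$.

\step{Step 2 (the screened potential is small outside $E$)} By \eqref{eq:Gamma bounds},
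\[
\sqrt{e_s(x)}\le C\sum_{r\in2^{\mathbb Z}}e^{-r/8s}\,r^{1-d}\,\nu(B_r(x)).
\]
For $x\notin E$ we have $r^{1-d}\nu(B_r(x))\le\kappa^{-8d}$. Since $\int\nu(B_r(x))\,dx\le Cr^d$, it follows that
\[
\int_{\R^d\setminus E}\big(r^{1-d}\nu(B_r(x))\big)^2\,dx\le C\kappa^{-8d}\,r .
\]
Minkowski's inequality now gives
\begin{equation}\label{eq:off E}
\int_{\R^d\setminus E}e_s\le C\kappa^{-8d}\Big(\sum_{r\in2^{\mathbb Z}}r^{1/2}e^{-r/8s}\Big)^2\le C\kappa^{-8d}s=C\kappa .
\end{equation}

\step{Step 3 (the short-range term)} At a.e.~point of $E$, the symmetric matrix $\nabla g$ satisfies $\tr\nabla g\ge2\zeta-C\kappa$ and $\nabla g\le(\zeta+C\kappa)\,\Id$. Hence, a.e.~in $E$,
\[
T_s:\nabla g\ge(\zeta-C\kappa)\,e_s-(\zeta+C\kappa)\,|\nabla V_s|^2\ge\zeta\,s^{-2}|V_s|^2-C\kappa\,e_s .
\]
Outside $E$ we use $|T_s:\nabla g|\le Ce_s$ and \eqref{eq:off E}. Since $\int e_s\le CI(\nu)\le C$, we get
\[
\int T_s:\nabla g\ge s^{-2}\int\zeta\,|V_s|^2-C\kappa .
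\]
By \eqref{eq:Gamma bounds}, $\xi\cdot V_s(x)=\Gamma_s*\nu(x)\ge C^{-1}s^{2-d}\nu(B_s(x))$. Therefore
\begin{equation}\label{eq:short}
\int T_s:\nabla g\ge C^{-1}\int_{\frac12P}\mathcal E_{\beta_1n}\,dx-C\kappa .
\end{equation}

\step{Step 4 (the long-range term)} Let $\theta:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set $\tilde K(x,y)=\theta(|x-y|/\rho)\,K(x,y)$. By \eqref{eq:k bounds} and \eqref{eq:g},
\[
|K-\tilde K|\le C\kappa^2|x-y|^{2-d},\qquad-C\kappa|x-y|^{2-d}\le\tilde K\le C|x-y|^{2-d},\qquad|\nabla\tilde K|\le C\rho^{1-d}.
\]
Write $c=c_{\beta_2n}$. The measure $\sigma-c\,\nu$ gives zero mass to each dyadic cube of side $t$, and its total variation is at most $C$. So replacing $\sigma$ by $c\,\nu$ in the double integral of $\tilde K$ costs at most $Ct\rho^{1-d}=C\kappa$. Thus
\[
\iint K\,d\sigma\cdot d\sigma\ge\iint\tilde K(x,y)\,c(x)\cdot c(y)\,d\nu(x)\,d\nu(y)-C\kappa .
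\]
The function $c_0$ is constant on $P$. Let $A=\{x\in P:|c(x)-c_0|>|c_0|/2\}$. Since $|c_0|\ge C^{-1}$, we have $\nu(A)\le C\int_P|c-c_0|^2d\nu$. If $x,y\notin A$, then $c(x)\cdot c(y)\ge0$, so these pairs contribute at least $-C\kappa\,I(\nu)$. By \eqref{eq:Theta cubes}, the other pairs contribute at least
\[
-C\,\nu(A)\,\sup_{x\in P}\int_{|x-y|\ge\rho}\frac{d\nu(y)}{|x-y|^{d-2}}\ge-C\,\nu(A)\log(1/\rho)\ge-C\,n\,\nu(A).
\]
We have shown that
\begin{equation}\label{eq:long}
\iint K\,d\sigma\cdot d\sigma\ge-C\kappa-C\,n\int_P|c_{\beta_2n}-c_0|^2\,d\nu .
\end{equation}
Inserting \eqref{eq:short} and \eqref{eq:long} into \eqref{eq:split} proves \eqref{eq:local}.
\end{proof}

\subsection{Summation over scales and compactness}

\begin{proposition}[Absence of concentration]\label{prop:tail}
If $U\in\Scal(B_4,\Lambda)$ and $\|\nabla U\|_{L^2(B_4)}+\Lambda\le1$, then for every integer $J\ge1$,
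\begin{equation}\label{eq:tail}
\iint_{\{x,y\in B_1\,:\,|x-y|<2^{-J}\}}\frac{d\nu(x)\,d\nu(y)}{|x-y|^{d-2}}\le C\,J^{-1/3}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:mon}, $I(\nu\mres B_2)\le C$, so we may assume that $J$ is large. Fix a dyadic grid, and let $\Dcal_j'$ be the family of cubes of $\Dcal_j$ that meet $B_{3/2}$. For $j\ge J/2$ these cubes satisfy $P^*\subset B_2$. The balls $P^*$ of one generation have bounded overlap, so
\begin{equation}\label{eq:sum Theta}
\sum_{P\in\Dcal_j'}\Theta(P)^2\,2^{-j(d-2)}\le C .
\end{equation}
Moreover,
\[
\sum_{j\ge J/2}\ \sum_{P\in\Dcal_j'}2^{j(d-2)}\nu(P)^2\le C\,I(\nu\mres B_2)\le C .
\]
Hence there is a generation $j_0\in[J/2,J]$ for which the inner sum is at most $C/J$. By \eqref{eq:sum Theta} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:good generation}
\sum_{P_0\in\Dcal_{j_0}'}\Theta(P_0)\,\nu(P_0)\le CJ^{-1/2}.
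\end{equation}

Let $n=\lceil2\log_2J\rceil$. The increments of the bounded martingale $(c_j)$ are orthogonal in $L^2(\nu\mres P_0)$ for $j\ge j_0$. So each $P_0\in\Dcal'_{j_0}$ satisfies
\begin{equation}\label{eq:martingale}
\sum_{j\ge j_0}\int_{P_0}|c_{j+\beta_2n}-c_j|^2\,d\nu\le\beta_2n\sum_{j\ge j_0}\int_{P_0}|c_{j+1}-c_j|^2\,d\nu\le C\,n\,\nu(P_0).
\end{equation}
We now sum \eqref{eq:local} over $P\in\Dcal_j'$ and over $J\le j\le3J$. Each such $P$ lies in some $P_0\in\Dcal_{j_0}'$, and $\Theta(P)\le C\Theta(P_0)$ by \eqref{eq:Theta cubes}. Using \eqref{eq:sum Theta}--\eqref{eq:martingale}, we find
\[
\sum_{j=J}^{3J}\ \sum_{P\in\Dcal_j'}\int_{\frac12P}\mathcal E_{j+\beta_1n}\,dx\le C\big(J\,2^{-n}+n^2J^{-1/2}\big)\le CJ^{-1/3}.
\]
The functions $\mathcal E_i$ and the right side do not depend on the grid. Average over the translates of the standard grid by vectors of $[0,1)^d$. A given point lies in the central half of its cube of generation $j$ for a fraction $2^{-d}$ of these translates. Since $\beta_1n\le J$ for large $J$, we obtain
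\[
\sum_{i=2J}^{3J}\int_{B_{3/2}}\mathcal E_i\,dx\le CJ^{-1/3}.
\]
Summing this bound along a geometric sequence of values of $J$ gives $\sum_{i\ge J}\int_{B_{3/2}}\mathcal E_i\le CJ^{-1/3}$.

Finally, let $x,y\in B_1$ satisfy $2^{-i-1}\le|x-y|<2^{-i}$. The points within distance $2^{-i}$ of both form a subset of $B_{3/2}$ of measure at least $C^{-1}2^{-id}$. By Fubini's theorem, these pairs contribute at most $C\int_{B_{3/2}}\mathcal E_i$ to the left side of \eqref{eq:tail}. The diagonal is $\nu\otimes\nu$-negligible because $I(\nu\mres B_2)<\infty$, and \eqref{eq:tail} follows.
\end{proof}

\begin{corollary}[Strong compactness]\label{cor:compact}
Let $U_k\in\Scal(\Om,\Lambda_k)$, with $\Lambda_k\to\Lambda$ and $U_k\rightharpoonup U$ weakly in $W^{1,2}_\loc(\Om)$. Then $U_k\to U$ strongly in $W^{1,2}_\loc(\Om)$, and $U\in\Scal(\Om,\Lambda)$.
\end{corollary}

\begin{proof}
Conditions \eqref{H1}--\eqref{H2} pass to strong limits. By scaling and covering, it suffices to show that the gradients of the maps in Proposition \ref{prop:tail} form a precompact subset of $L^2(B_{1/2})$. For such a map, let $V_s=\Gamma_s*(\sigma\mres B_1)$ and write
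\[
U=(U+V_\infty)-(V_\infty-V_s)-V_s .
\]
The first term has constant Laplacian and bounded energy in $B_1$. The second has bounded energy, and its Laplacian $-s^{-2}V_s$ has norm at most $C/s$ in $L^2(\R^d)$. For fixed $s$, the gradients of these two terms therefore range in a precompact subset of $L^2(B_{1/2})$. For the third term, Lemma \ref{lemma:virial}, \eqref{eq:Gamma bounds} and \eqref{eq:tail} give, for every $J$,
\[
\int|\nabla V_s|^2\le CJ^{-1/3}+C\exp\big(-2^{-J}/2s\big).
\]
Thus $\|\nabla V_s\|_{L^2}\to0$ as $s\to0$, uniformly in $U$. The family of gradients is totally bounded.
\end{proof}

\subsection{Decay of the energy}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Part (ii) is contained in Corollary \ref{cor:compact}.

\step{To prove the H\"older estimate} We claim that there is $\theta\in(0,1)$, depending only on $d$ and on the basis, such that
\begin{equation}\label{eq:decay}
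\Theta(x,\theta r)\le\tfrac12\,\Theta(x,r)\qquad\mbox{whenever }U\in\Scal(B_r(x),\Lambda).
\end{equation}
If not, there are $U_k\in\Scal(B_1,\Lambda_k)$ of zero mean with $\Theta_{U_k}(0,1)=1$ and $\Theta_{U_k}(0,1/k)>1/2$. By Lemma \ref{lemma:mon} and Corollary \ref{cor:compact}, a subsequence converges to some $U\in\Scal(B_1,\Lambda)$ with $\Theta_U(0,r)\ge1/2$ for all $r\in(0,1)$.

Apply Corollary \ref{cor:compact} again, to the maps $U(r\,\cdot)-\fint_{B_r}U$ as $r\to0$. We obtain $U_0\in\Scal(\R^d,0)$ such that $\Theta_{U_0}(0,\cdot)$ is a constant not less than $1/2$. By Lemma \ref{lemma:mon}, $U_0$ is homogeneous of degree zero. Each $\xi_i\cdot U_0$ is then a subharmonic function with constant spherical means. It is therefore harmonic, and by homogeneity it is constant. So $U_0$ is constant, a contradiction.

Iterating \eqref{eq:decay} gives $\alpha\in(0,1)$ such that every $U\in\Scal(B_1,\Lambda)$ satisfies
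\begin{equation}\label{eq:Morrey}
\int_{B_r(x)}|\nabla U|^2\le C\,r^{d-2+2\alpha}\big(\|\nabla U\|_{L^2(B_1)}+\Lambda\big)^2\qquad\mbox{for }x\in B_{3/4},\ r\le\tfrac14 .
\end{equation}
Morrey's lemma yields the H\"older estimate.

\step{To prove the higher integrability} For every $\e>0$ there is $C(\e)$ such that, whenever $U\in\Scal(B_{2r}(x),\Lambda)$,
\begin{equation}\label{eq:reverse}
\fint_{B_r(x)}|\nabla U|^2\le\e\Big(\fint_{B_{2r}(x)}|\nabla U|^2+\Lambda^2r^2\Big)+C(\e)\Big(\fint_{B_{2r}(x)}|\nabla U|\Big)^2 .
\end{equation}
Otherwise we could rescale to $r=1$ and normalize the first bracket to be $1$. This would produce a sequence with $\nabla U_k\to0$ in $L^1(B_2)$ and $\fint_{B_1}|\nabla U_k|^2\ge\e$, contradicting Corollary \ref{cor:compact}. For $\e$ below a dimensional constant, \eqref{eq:reverse} is the hypothesis of Gehring's lemma in the form of Giaquinta and Modica \cite[Chapter V, Proposition 1.1]{Gia}. That lemma gives the $L^p$ estimate for some $p>2$.
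\end{proof}

\section{Stationary maps and their regularity: Proofs of Theorems \ref{thm:Q} and \ref{thm:fb}}\label{s:applications}

\subsection{Ordered projections}
We refer to \cite{DLS} for the calculus of $Q$-valued Sobolev maps. Let $u\in W^{1,2}_\loc(\Om;\Acal_Q(\R^m))$, and let $e_1,\dots,e_m$ be the standard basis of $\R^m$. For each $l$, arrange the numbers $u_i\cdot e_l$ in decreasing order as $w^l_1\ge\dots\ge w^l_Q$. The map
\[
U=(w_i^l)_{i\le Q,\ l\le m}:\Om\to\R^{mQ}
\]
is a Lipschitz function of $u$, so it belongs to $W^{1,2}_\loc$. At almost every point, the pairs $(w^l_i,\nabla w^l_i)$ are a rearrangement of the pairs $(u_i\cdot e_l,Du_i^\top e_l)$. In particular,
\begin{equation}\label{eq:same stress}
\nabla U^\top\nabla U=\sum_iDu_i^\top Du_i\qquad\mbox{a.e.}
\end{equation}
Thus \eqref{eq:Q inner} says exactly that $\Div T_U=0$.

\begin{lemma}[Subharmonicity of partial sums]\label{lemma:partial sums}
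If $u$ satisfies \eqref{eq:Q outer}, then $w_1^l+\dots+w_k^l$ is subharmonic for all $l\le m$ and $k\le Q$. For $k=Q$ it is harmonic.
\end{lemma}

\begin{proof}
We fix $l$ and drop it from the notation $w^l_i$. For $k=Q$, take $\psi=\varphi(x)e_l$ in \eqref{eq:Q outer}. Now let $k<Q$. For $\e>0$, set $\Phi(z)=\e\log(1+e^{z/\e})$. Then $\Phi'$ increases from $0$ to $1$, the function $\Phi''$ is positive and bounded, and $0\le\Phi(z)-z^+\le\e$. For a smooth function $t$ and for $\varphi\in C_c^\infty(\Om;[0,\infty))$, test \eqref{eq:Q outer} with $\psi=\varphi(x)\,\Phi'(y\cdot e_l-t(x))\,e_l$. This gives
\begin{equation}\label{eq:outer t}
\int\sum_i\Phi'(w_i-t)\,\nabla w_i\cdot\nabla\varphi+\int\varphi\sum_i\Phi''(w_i-t)\,\nabla w_i\cdot\nabla(w_i-t)=0 .
\end{equation}
By approximation, \eqref{eq:outer t} holds for every $t\in W^{1,2}_\loc(\Om)$.

For $z\in\R^Q$, define
\[
F_\e(z)=\min_{t\in\R}\Big\{kt+\sum_i\Phi(z_i-t)\Big\}.
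\]
The minimum is attained at the unique solution $t(z)$ of $\sum_i\Phi'(z_i-t)=k$. By the implicit function theorem, $t(z)$ is smooth with partial derivatives in $[0,1]$, and $\pa_iF_\e(z)=\Phi'(z_i-t(z))$. Use $t=t(w(x))$ in \eqref{eq:outer t}. Differentiating the equation that defines $t$ gives $\sum_i\Phi''(w_i-t)\nabla(w_i-t)=0$. So \eqref{eq:outer t} becomes
\[
\int\nabla\big(F_\e(w)\big)\cdot\nabla\varphi=-\int\varphi\sum_i\Phi''(w_i-t)\,|\nabla(w_i-t)|^2\le0 .
\]
Hence $F_\e(w)$ is subharmonic. As $\e\to0$, it converges uniformly to
\[
\min_t\Big\{kt+\sum_i(w_i-t)^+\Big\}=w_1+\dots+w_k .\qedhere
\]
\end{proof}

\subsection{Zero sets}
With Theorem \ref{thm:general} in hand, the classical argument of Almgren and Federer applies.

\begin{lemma}[Dimension of the zero set]\label{lemma:zero set}
Let $B\subset\R^d$ be a ball. Suppose that $W\in\Scal(B,0)$ satisfies $\Delta|W|^2=2|\nabla W|^2$ and $W\not\equiv0$. Then $\{W=0\}$ has Hausdorff dimension at most $d-1$.
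\end{lemma}

\begin{proof}
For $B_r(x)\subset B$, set $D(r)=r^{2-d}\int_{B_r(x)}|\nabla W|^2$ and $H(r)=r^{1-d}\int_{\pa B_r(x)}|W|^2$. The equation for $|W|^2$ and \eqref{eq:D'} give
\[
\frac r2\,H'=D=r^{2-d}\int_{\pa B_r(x)}W\cdot\pa_rW,\qquad D'=2r^{2-d}\int_{\pa B_r(x)}|\pa_rW|^2 .
\]
By the Cauchy--Schwarz inequality, the frequency $N=D/H$ is non-decreasing where $H>0$, and it is constant only if $W$ is homogeneous about $x$. Since $r(\log H)'=2N$, positivity of $H$ at one radius implies positivity at all smaller radii. As $B$ is connected, it follows that $W$ does not vanish on any open set.

Let $W(x)=0$. By Theorem \ref{thm:general}, the rescalings $H(r)^{-1/2}W(x+r\,\cdot)$ converge along a subsequence as $r\to0$, locally uniformly and strongly in $W^{1,2}_\loc(\R^d)$. The limit is non-zero, satisfies the same hypotheses, and vanishes at the origin. It has constant frequency, so it is homogeneous. Limits of zeros of the rescalings are zeros of the limit. If $W$ is itself homogeneous about the origin and $x\neq0$, the limit is invariant in the direction $x$, and it keeps all the translation invariances of $W$.

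These are the hypotheses of Federer's dimension reduction \cite[Appendix A]{Sim}. If the zero set had positive $\mathcal H^\gamma$ measure for some $\gamma>d-1$, repeated blow-ups at points of positive upper density would lead to a non-zero map that vanishes at the origin and is invariant under all translations. This is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Q}}
The $mQ$ partial sums in Lemma \ref{lemma:partial sums} form a basis of the linear functionals on $\R^{mQ}$. By that lemma and \eqref{eq:same stress}, $U\in\Scal(\Om,0)$ with respect to this basis, and $|\nabla U|=|Du|$.

\step{To prove {\rm (i)}} The $L^p$ estimate follows from Theorem \ref{thm:general} and scaling. Moreover, \eqref{eq:Morrey} holds with $|Du|$ in place of $|\nabla U|$. The space $\Acal_Q(\R^m)$ admits a bi-Lipschitz embedding in a Euclidean space \cite[Theorem 2.1]{DLS}. Morrey's lemma, applied to the composition of $u$ with this embedding, gives the H\"older estimate.

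\step{To prove {\rm (ii)}} The ordered projections of $u_k$ converge to those of $u_\infty$ in $L^2_\loc$. By Corollary \ref{cor:compact} they converge strongly in $W^{1,2}_\loc$. The claim follows from \eqref{eq:same stress}.

\step{To prove {\rm (iii)}} Let $\#u(x)$ be the number of distinct values of $u$ at $x$. Let $\Sigma$ be the set of points that have no neighborhood on which $\#u$ is constant. It is relatively closed.

Fix $x_0\in\Om$, and write $u(x_0)=\sum_jq_j\dm{y_j}$ with distinct points $y_j$. By continuity, on a small ball $B$ about $x_0$ we can write $u=\sum_ju^j$. Here $u^j$ is a $q_j$-valued Sobolev map with values in a small closed ball about $y_j$, and these balls are disjoint. Cutting off $\psi$ in the variable $y$, we see that each $u^j$ satisfies \eqref{eq:Q outer} on $B$. So its average $h_j$ is harmonic, and Lemma \ref{lemma:partial sums} applies to it.

Let $W$ be the map whose components are the ordered projections of all the $u^j$, each decreased by the corresponding component of $h_j$. The partial sums within each group are subharmonic. Furthermore,
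\[
T_W=T_U-\sum_jq_j\,T_{h_j},
\]
and the right side is divergence free. Hence $W\in\Scal(B,0)$. Testing \eqref{eq:Q outer} for $u^j$ with $\psi=\varphi(x)\,(y-h_j(x))$ and summing over $j$ gives $\Delta|W|^2=2|\nabla W|^2$. Finally,
\[
\{x\in B:\#u(x)=\#u(x_0)\}=\{W=0\}.
\]

If $x_0\notin\Sigma$, then $W=0$ near $x_0$, which means that $u=\sum_jq_j\dm{h_j}$ there. If $x_0\in\Sigma$, then $W\not\equiv0$, and Lemma \ref{lemma:zero set} shows that $\{W=0\}$ has dimension at most $d-1$. Thus, for each $k\le Q$, the set $\Sigma\cap\{\#u=k\}$ has dimension at most $d-1$ in a neighborhood of each of its points. A countable covering completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:fb}}
We first recall what we need from \cite{NRS}. Let $v$ satisfy \eqref{eq:v inner}--\eqref{eq:v ineq}, with $G$ as in \eqref{eq:G}, and identify $v$ with its precise representative. For $x\in\Om\cap\pa\{v=0\}$, set
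\[
H_x(r)=r^{1-d}\int_{\pa B_r(x)}v^2,\qquad N_x(r)=\frac{r^{2-d}\int_{B_r(x)}|\nabla v|^2}{H_x(r)} .
\]
By \cite[Sections 2.2 and 2.4]{NRS}, $H_x(r)>0$ for small $r$, the limit $N_x(0^+)$ exists, and
\begin{equation}\label{eq:logH}
r\,(\log H_x)'(r)=2N_x(r)+O(r^2).
\end{equation}
By \cite[Theorem 2.2, Sections 3 and 4.4]{NRS}, both conclusions of Theorem \ref{thm:fb} hold provided that
\begin{equation}\label{eq:freq bound}
\inf\big\{N_x(0^+):x\in K\cap\pa\{v=0\}\big\}>0\qquad\mbox{for every compact set }K\subset\Om .
\end{equation}
It remains to prove \eqref{eq:freq bound}.

Let $\Lambda=\frac12\max_{[0,1]}|G'|$. Condition \eqref{eq:v ineq} gives $\Delta v\ge-\Lambda$. Condition \eqref{eq:v inner} gives $\Div T_v=-\frac12G'(v)\nabla v$. Hence $v\in\Scal(\Om,\Lambda)$ with $M=1$ and $\xi_1=1$. By Theorem \ref{thm:general}, $v$ is locally H\"older continuous with an exponent $\alpha$ depending only on $d$.

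Let $x\in\Om\cap\pa\{v=0\}$. Then $v(x)=0$ by continuity, and so $H_x(r)=O(r^{2\alpha})$ as $r\to0$. On the other hand, \eqref{eq:logH} shows that $\log H_x(r)/\log r\to2N_x(0^+)$. Therefore $N_x(0^+)\ge\alpha$, which proves \eqref{eq:freq bound}.\qed

\end{document}
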